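\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ss}{SS}
\DeclareMathOperator{\id}{id}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\mh}{\mu hom}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\Four}{\mathfrak F}\newcommand{\dd}{\diamond}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
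\newcommand{\bP}{\mathbf P}\newcommand{\Gm}{\mathbf G_m}

\title[The Abbes--Saito construction in mixed characteristic]
{The Abbes--Saito construction in mixed characteristic:
microlocalization in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Abbes and Saito measure the wild ramification of an \'etale sheaf by a specialization along the diagonal of a self-product over a base field. We carry out such a specialization for regular schemes of mixed characteristic, using the self-product of the associated $v$-sheaf. This yields a constructible complex $\mh(\cF,\cG)$ on the Frobenius--Witt cotangent bundle. We prove that the support of $\mh(\cF,\cF)$ is the singular support of $\cF$, which extends a theorem of Saito, Xiong and Yang to arithmetic schemes. We also obtain microlocal cut-off functors, and the non-characteristic theorem for pairs of sheaves.
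\end{abstract}
\maketitle

\section*{Introduction}
In the theory of Kashiwara and Schapira \cite{KS}, the micro-support of a sheaf $\cF$ on a manifold $X$ is the support of a complex $\mh(\cF,\cF)$ on $T^*X$. This complex is obtained by specializing along the diagonal of $X\times X$ and taking a Fourier transform. Abbes and Saito \cite{AS} adapted the recipe to a trait of characteristic $p$, with a dilatation of the diagonal, and extracted from it the differential forms that govern wild ramification. Teyssier \cite{Te} transported their construction to differential modules in characteristic zero, where it gives the leading terms of the Levelt--Turrittin decomposition. Recently, Saito, Xiong and Yang \cite{SXY} proved that on a smooth variety over a perfect field the support of $\mh(\cF,\cF)$ is Beilinson's singular support \cite{Be}.

All these constructions need a base field. If $X$ is regular and flat over $\mathbf Z_p$, the product $X\times_{\mathbf Z_p}X$ misses one direction; for $X=\Spec\mathbf Z_p$ it is reduced to its diagonal. Saito \cite{Sa2,Sa3} has nevertheless defined a cotangent bundle $FT^*X$ of rank $\dim X$ on the fibre at $p$, and a notion of micro-support inside it. We ask whether this bundle is conormal to some diagonal, and whether sheaves can be microlocalized on it.

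We answer both questions affirmatively. We dilate the diagonal of $X^\dd\times X^\dd$, where $X^\dd$ is Scholze's $v$-sheaf, and show in \ref{differential} that the dilatation reduces canonically to the dual of $FT^*X$. Theorem \ref{main} says that the resulting complex $\mh(\cF,\cG)$ is constructible, that its direct image is $\cHom(\cF,\cG)$ on the fibre at $p$, and that
\[
\supp\mh(\cF,\cF)=\Ss(\cF).
\]
There is no restriction on the dimension, the ramification or the prime $p$. Theorem \ref{cutoff} interprets the cohomology of $\mh$ over an arbitrary open set as morphisms in a localized category. Theorem \ref{pairs} is a consequence whose statement involves only schemes: if $\Ss(\cF)$ and $\Ss(\cG)$ meet only in the zero section, then $\cHom(\cF,\Lambda)\otimes\cG\simeq\cHom(\cF,\cG)$ near the fibre at $p$. Over a field, one proves this by restricting to the diagonal.

Several ideas are borrowed. The use of $\Spd\mathbf Z_p\times\Spd\mathbf Z_p$ as a self-product comes from \cite{SW}. The congruence between untilts that defines our dilatation goes back to Deligne's close local fields \cite{De} and to the distance of Fargues and Fontaine \cite{FF}. Our cut-off functors are modelled on those of \cite[\S5.2]{KS} and on Tamarkin's projectors \cite{Ta}. The existence of the singular support in mixed characteristic, with a bound on its dimension, is the subject of the preprint \cite{Ex}. Existence also follows from our proof, but we do not claim it as new. No result of \cite{Ex} or \cite{SXY} is used.

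For the proof, we first let sheaves on $FT^*X$ act by convolution along the dilatation. A d\'evissage by alterations then reduces $\mh$ to Verdier's specialization along regular subschemes, which gives constructibility and one inclusion between the supports. The other inclusion is obtained by letting the radius of the dilatation tend to zero.

\section{Notation}

\subsection{}\label{fourier}
Let $\ell\ne p$ be primes. Let $k$ be a perfect field of characteristic $p$ and of finite $\ell$-cohomological dimension, for instance finite or algebraically closed, and let $W=W(k)$. Unless otherwise stated, schemes are separated and of finite type over $W$, not necessarily flat. We put $X_0=X\otimes k$, and ``near $X_0$'' means on a Zariski neighbourhood of $X_0$. The coefficients lie in a finite field $\Lambda$ of characteristic $\ell$ with a nontrivial character $\psi:\mathbf F_p\to\Lambda^\times$. All functors are derived, and supports are closed.

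For a vector bundle $V$ of rank $n$ over a $k$-scheme, let $\Four:D(V)\to D(V^\vee)$ be the Fourier transform with kernel $\mathcal L_\psi$, without shift \cite{La}. Let $\delta_0$ be the constant sheaf on the zero section. The functor $\Four$ is an equivalence which takes $!$-convolution $\star$ to $\otimes$, $\delta_0$ to $\Lambda$, and $\Lambda(n)[2n]$ to $\delta_0$. For a linear map $u$ one has $\Four u_!=u^{\vee*}\Four$, and $\Four u^!=u^\vee_*\Four$ if $u$ is surjective.

\subsection{}\label{FW}
Put $\sigma(a,b)=((a+b)^p-a^p-b^p)/p$. An \emph{FW-derivation} is a map $w$ from a ring to a module such that
\[
w(a+b)=w(a)+w(b)-\sigma(a,b)w(p),\qquad w(ab)=b^pw(a)+a^pw(b).
\]
We recall some facts from \cite{Sa2,Sa3}. For $X$ regular, the target $F\Omega^1_X$ of the universal FW-derivation is locally free on $X_0$. Its fibre at a closed point is the Frobenius pull-back of $\mathfrak m/\mathfrak m^2$. We write $FT^*X\to X_0$ for the corresponding vector bundle. The points of the dual bundle $FTX$ are the FW-derivations.

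For $q:P\to X$ smooth, $dq:FTP\to q^*FTX$ is surjective, and its kernel is the Frobenius pull-back of the relative tangent bundle. For a closed immersion $i:Y\to P$ of regular schemes with normal bundle $N$, there is an exact sequence
\[
0\to FTY\to i^*FTP\xrightarrow{\rho}FN\to0,
\]
where $FN$ is the Frobenius pull-back of $N_0$. We identify sheaves on $N_0$ and on $FN$ by the relative Frobenius. This is compatible with $\Four$.

Let $C\subset FT^*X$ be closed and conical. A morphism $h:Y\to X$ of regular schemes is \emph{$C$-transversal} if $h^*C$ meets the kernel of $h^*FT^*X\to FT^*Y$ only in the zero section. This is an open condition on $Y_0$, and when it holds the image $h^\circ C\subset FT^*Y$ is closed. For $\cF\in D^b_c(X)$, the morphism $h$ is \emph{$\cF$-transversal} if $h^*\cF\otimes h^!\Lambda\to h^!\cF$ is an isomorphism.

Following \cite{Sa3}, we say that $\cF$ is \emph{micro-supported on $C$} if $\supp\cF\cap X_0$ lies in the projection of $C$, and if every $C$-transversal $h$ is $\cF$-transversal near $Y_0$. The smallest such $C$, if there is one, is the \emph{singular support} $\Ss(\cF)$.

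By Gabber's purity theorem \cite{ILO}, $h^!\Lambda$ is invertible. So if $h$ is $\cF$-transversal, then $h'$ is $h^*\cF$-transversal if and only if $hh'$ is $\cF$-transversal. In particular, if $\cF$ is micro-supported on $C$ and $h$ is $C$-transversal, then $h^*\cF$ is micro-supported on $h^\circ C$.

\subsection{}\label{diamonds}
We use small $v$-sheaves over $\Spd k$, and products are taken over $\Spd k$. We write $D(-)$ for the category $D_{\text{\'et}}(-,\Lambda)$ of \cite{Sc}. Points are taken in strictly totally disconnected perfectoid pairs $(R,R^+)$ over $k$, and geometric points in pairs $(L,L^+)$ with $L$ an algebraically closed field. Put $\bar R=R^+/R^{\circ\circ}$. The ring $W(R^+)$ is henselian along the kernel of $W(R^+)\to\bar R$.

An element $\xi\in W(R^+)$ is \emph{primitive} if its image in $W(\bar R)$ is $p$ times a unit. It defines an untilt $\theta:W(R^+)\to R^{\sharp+}=W(R^+)/\xi$, and we put $u^\sharp=\theta([u])$. A point of $X^\dd$ consists of an ideal $(\xi)$ with $\xi$ primitive and a $W$-point $x\in X(R^{\sharp+})$. We write $\bB^d$ for the ball $(R,R^+)\mapsto(R^+)^d$. The following facts will be used.
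\begin{enumerate}
\item[(D1)] The sheaf $X^\dd$ is open in the $v$-sheaf attached to $X$ in \cite[\S27]{Sc}. Pull-back to the latter commutes with $\otimes$, with $f^*$ and $f_!$, and with $f_*$ on constructible complexes \cite[27.1, 27.5, 27.6]{Sc}. Hence pull-back $D^b_c(X)\to D(X^\dd)$ commutes with proper direct images, with direct images from Zariski open subsets, with $i^!$ for closed immersions, and with $\cHom$. We omit it from the notation.
\item[(D2)] A morphism $\varphi$ of $v$-sheaves is called \emph{smooth} if it is $\ell$-cohomologically smooth. Then $\varphi^*$ commutes with direct images and $\cHom$. It has a left adjoint $\varphi_\natural=\varphi_!(-\otimes\varphi^!\Lambda)$, which satisfies base change and the projection formula \cite[\S\S23--24]{Sc}.
\item[(D3)] On $D^+$, direct image by a qcqs morphism commutes with every base change. Cohomology takes cofiltered limits of spatial diamonds to colimits \cite[17.6, 14.9]{Sc}.
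\item[(D4)] Over $\Spa(L,L^+)$, a disc has $\varphi_\natural\Lambda=\Lambda$. For an annulus or a punctured disc with coordinate $t$, the class $1$ and the Kummer class of $t$ identify $\varphi_\natural\Lambda$ with the dual of $\Theta=\Lambda\oplus\Lambda(-1)[-1]$ (see \cite{Hu}).
\end{enumerate}

\section{The Abbes--Saito construction}

\subsection{Geometric prologue}
A \emph{reduction} of a $v$-sheaf $\cY$ to an arbitrary $k$-scheme $Z$ is a functorial rule sending $y\in\cY(R,R^+)$ to $\bar y\in Z(\bar R)$; compare \cite{Gl}. For $U\to Z$ \'etale, the pairs formed by a point $y$ and a lift of $\bar y$ to $U$ form a sheaf \'etale over $\cY$. Indeed, an \'etale $\bar R$-scheme lifts to an \'etale formal $R^+$-scheme, and one takes the generic fibre. We obtain adjoint functors
\[
\lambda^*:D(Z)\to D(\cY),\qquad\lambda_*:D(\cY)\to D(Z).
\]
The letter $\lambda$ will serve for all reductions. For example, $X^\dd$ reduces to $X_0$. For $Z\subset X_0$ closed, we write $]Z[$ for the open subsheaf of points that reduce into $Z$.

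Over $(L,L^+)$, the ball $\bB^d$ reduces to $\bA^d_{\bar L}$, and on $D^+$ we have
\begin{equation}\label{ball}
\id\simeq\lambda_*\lambda^*.
\end{equation}
Indeed, the description of the stalks of $\lambda_*$ in \cite[3.5.8--3.5.11]{Hu} reduces this to the constant sheaf. That case follows from \cite[3.5.13]{Hu} and the local acyclicity of smooth morphisms. For $d=0$, the functor $\lambda^*$ is an equivalence.

Let $\cY$ be a $v$-sheaf over $\Spd W$ with functions $U_1,\dots,U_d$ taking values in $R^{\sharp+}$. Their \emph{root cover} $\pi:\cY'\to\cY$ parametrizes the $u\in(R^+)^d$ with $u_i^\sharp=U_i$. It is the limit of the pull-backs of the finite flat maps $\bA^d_W\to\bA^d_W$ raising the coordinates to the power $p^a$. So it is proper and quasi-pro-\'etale. The traces divided by $p^{ad}$ give a retraction of $\Lambda\to\pi_*\Lambda$. By the projection formula,
\begin{equation}\label{split}
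\id\to\pi_*\pi^*\quad\text{is split injective.}
\end{equation}

From now on $X$ is regular. Put $S=\Spd k((t))$ and $\cX=X^\dd\times S$, and use the same convention for other schemes. A point of $\cX$ is a point $x=(\xi,x)$ of $X^\dd$ together with a pseudo-uniformizer $t$ of $R$. We attach to it the ideal $J_x=(\xi,[t])$ of $W(R^+)$.

\begin{definition}
The \emph{dilatation of the diagonal} is the subsheaf $T\subset\cX\times_S\cX$ of pairs $(x,x')$ such that $J_x=J_{x'}$ and such that $x$ and $x'$ have the same image in $X(W(R^+)/J_x)$. We then write $x\sim x'$.
\end{definition}

This is an equivalence relation, with projections $p_1,p_2$ and diagonal $\Delta$. If a primitive element equals $\alpha\xi+\beta[t]$, then reduction to $W(\bar R)$ shows that $\alpha$ is a unit. Thus
\begin{equation}\label{generate}
\text{any primitive element of $(\xi,[t])$ generates this ideal together with $[t]$.}
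\end{equation}
For $X$ affine, it follows that $T$ is defined by the inequalities
\[
|\theta'(\xi)|\le|t^\sharp|,\qquad|x'(f)-\theta'(a)|\le|t^\sharp|
\]
in the untilt of $x'$. Here $f$ runs through generators of $\mathcal O(X)$, and $a\in W(R^+)$ lifts $x(f)$. In particular $T$ is open.

Call $a$ a \emph{good lift} of $x(f)$ if its image in $W(\bar R)$ is a Teichm\"uller element. Good lifts exist, and they are unique modulo $\mathfrak n\xi$, where $\mathfrak n=\ker(W(R^+)\to W(\bar R))$. For $x\sim x'$ and a good lift $a$ of $x(f)$, let
\[
\partial_{x,x'}(f)\in\bar R\quad\text{be the class of}\quad\bigl(x'(f)-\theta'(a)\bigr)/t^\sharp .
\]

\begin{proposition}[the reduction of the dilatation]\label{differential}
The map $w_{x,x'}=\partial_{x,x'}^{\,p}$ is a well-defined FW-derivation at $\bar x$. It is functorial in $X$, and $w_{x,x''}=w_{x,x'}+w_{x',x''}$. Thus $T$ reduces to $FTX$, and composition in $T$ reduces to addition.
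\end{proposition}
\begin{proof}
Put $J=J_x$. Since $p$ is not a zero divisor in $W(\bar R)$, we have $J\cap\mathfrak n=\mathfrak n\xi+([t])$. Define $\varepsilon:J\cap\mathfrak n\to\bar R$ by $\alpha\xi+\beta[t]\mapsto\bar\beta$. This is well defined because $t^\sharp$ is not a zero divisor. It is unchanged if $\xi$ is replaced by $\xi'$, because $\alpha\in\mathfrak n$. If $a$ and $a'$ are good lifts of $x(f)$ and $x'(f)$, then
\[
\partial(f)=\varepsilon(a'-a).
\]
This shows the independence of choices, the functoriality and the cocycle relation.

A product of good lifts is good, so $\partial(fg)=\bar f\partial(g)+\bar g\partial(f)$. Normalize $\xi$ and $\xi'$ to have image $p$ in $W(\bar R)$. Then $p-\xi$ and $p-\xi'$ are good lifts of $p$, so $\partial(p)=\varepsilon(\xi-\xi')$. Choose $c\in W(R^+)$ such that $pc$ has image $[\bar f]+[\bar g]-[\bar f+\bar g]$ in $W(\bar R)$. The addition law of Witt vectors gives $\bar c^{\,p}=-\sigma(\bar f,\bar g)$. If $a,b$ are good lifts of $x(f),x(g)$, then $a+b-c\xi$ is a good lift of $x(f+g)$, and similarly for $x'$. Hence
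\[
\partial(f+g)=\partial(f)+\partial(g)+\bar c\,\partial(p).
\]
It remains to take $p$-th powers.
\end{proof}

For a morphism $f:Y\to X$ of regular schemes, put
\[
T_f=\{(y,x)\in\cY\times_S\cX:\ f(y)\sim x\}.
\]
It reduces to $f^*FTX$. For a closed immersion $i:Y\to P$ of regular schemes with ideal $I$, let $\cT_Y\subset P^\dd\times S$ be the open subsheaf of points $z$ with $z(I)\subset t^\sharp R^{\sharp+}$. It reduces to $N_0$ by $g\mapsto z(g)/t^\sharp$, hence to $FN$. The map $p_2:T_i\to\cT_Y$ lies over $\rho$.

We say that $X$ is a \emph{chart} if $X=\{g=0\}\subset Q$, where $Q$ is affine with \'etale coordinates $f_1,\dots,f_n$ over $W$, and the $w(f_i)$ form a basis of $F\Omega^1_X$. A regular system of parameters at a closed point of $X_0$ defines a map to $\bA^n_W$ which is unramified there. So charts cover $X_0$. The module $F\Omega^1_Q$ has the basis $w(p),w(f_1),\dots,w(f_n)$, and the coefficient of $w(p)$ in $w(g)$ is invertible on $X_0$.

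Call $a\in Q(W(R^+))$ \emph{good} if its reduction $\bar a\in Q(\bar R)$ lies in $X$ and its coordinates $a_i$ have Teichm\"uller images in $W(\bar R)$. By Hensel's lemma, giving $a$ amounts to giving $\bar a$ and such lifts $a_i$ of the coordinates of $\bar a$.

\begin{lemma}\label{chart}
Let $X$ be a chart.
\begin{enumerate}
\item If $a$ is good, then $g(a)$ is primitive. So $a$ modulo $g(a)$ is a point $x_a$ of $X^\dd$.
\item Let $J=(\xi,[t])$, with $\xi$ primitive and $t\in R^{\circ\circ}$. Every point of $X(W(R^+)/J)$ lifts to a good point $a$, and any such lift satisfies $(g(a),[t])=J$. Taking $t=0$, every point of $X^\dd$ is of the form $x_a$.
\item Let $x=x_a$, and let $a(u)$ be the good point over $\bar a$ with coordinates $a_i+[tu_i]$. Then $u\mapsto x_{a(u)}$ is a root cover $\bB^n\to\{x':x'\sim x\}$, and $\partial_{x,x_{a(u)}}(f_i)=\bar u_i$.
\item The root cover of $X^\dd$ for $f_1,\dots,f_n$ is the tube $]X_0[\ \subset Q_0^\dd$, compatibly with the reductions.
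\end{enumerate}
\end{lemma}
\begin{proof}
(1) The second Witt coordinate of $a:\mathcal O(Q)\to W_2(\bar R)$ is an FW-derivation with $w(p)=1$ and $w(f_i)=0$. So it takes $g$ to a unit, while the first coordinate takes $g$ to $0$.

(2) The image of $J$ in $W(\bar R)$ is $(p)$, so the coordinates of the given point have lifts with Teichm\"uller images. The resulting $a$ lifts the point, by the uniqueness in Hensel's lemma. Then $g(a)\in J$, and \eqref{generate} applies.

(3) We have $a(u)\equiv a$ modulo $[t]$, so $x_{a(u)}\sim x$ by (2). For $x'\sim x$, put $U_i=(x'(f_i)-\theta'(a_i))/t^\sharp$. The equations $u_i^\sharp=U_i$ say that $a(u)$ lifts $x'$. By (2) this means $x'=x_{a(u)}$.

(4) In the same way, the root cover parametrizes the good points whose coordinates are of the form $[u_i]$. These are given by $\bar a\in X(\bar R)$ and lifts $u_i\in R^+$ of its coordinates.
\end{proof}

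\subsection{Statement of the theorems}
For $m$ prime to $p$, let $\cK_m$ be the direct image of $\Lambda$ by the $m$-th power map, on $\Gm$ or on $S$. Colimits over $m$ are taken for divisibility. For $\cF,\cG\in D(\cX)$, we define objects of $D(FT^*X)$ by
\begin{equation}\label{def}
\begin{split}
\mu_1(\cF,\cG)&=\Four\,\lambda_*\cHom_T(p_1^*\cF,p_2^!\cG),\\
\mh(\cF,\cG)&=\varinjlim_m\mu_1(\cF,\cG\otimes\cK_m).
\end{split}
\end{equation}
These definitions are local on $X$. They apply to complexes on $X$ by pull-back. Let $e:FT^*X\to X_0$ be the projection.

\begin{theorem}\label{main}
Let $X$ be a regular scheme of finite type over $W$, and let $\cF,\cG\in D^b_c(X)$.
\begin{enumerate}
\item The complex $\mh(\cF,\cG)$ is bounded and constructible, and
\[e_*\mh(\cF,\cG)\simeq\cHom(\cF,\cG)|_{X_0}.\]
\item The singular support of $\cF$ exists, and
\[
\supp\mh(\cF,\cF)=\Ss(\cF),\qquad\supp\mh(\cF,\cG)\subset\Ss(\cF)\cap\Ss(\cG).
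\]
\item Let $i:Y\to X$ be a closed immersion with $Y$ regular. Locally on $X$, the complex $\mh(i_*\Lambda,\cG)$ is the Fourier transform of the tame Verdier specialization of $\cG$ along $Y$, extended by zero from $FN^\vee$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{cutoff}
For every open $\Omega\subset FT^*X$, there are an exact endofunctor $E_\Omega$ of $D(\cX)$ and a morphism $c:E_\Omega\to\id$ with the following properties.
\begin{enumerate}
\item The morphisms $E_\Omega c$ and $cE_\Omega$ are isomorphisms, and $E_\Omega E_{\Omega'}\simeq E_{\Omega\cap\Omega'}$.
\item For $\cF\in D^b_c(X)$, we have $E_\Omega\cF=0$ if and only if $\Ss(\cF)\cap\Omega=\emptyset$.
\item Let $D(\cX;\Omega)$ be the Verdier quotient of $D(\cX)$ by the kernel of $E_\Omega$. For $\cF,\cG\in D^b_c(X)$,
\[
H^0(\Omega,\mh(\cF,\cG))\simeq\varinjlim_m\Hom_{D(\cX;\Omega)}(\cF,\cG\otimes\cK_m).
\]
\end{enumerate}
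\end{theorem}

\begin{theorem}\label{pairs}
Suppose that $\Ss(\cF)\cap\Ss(\cG)$ is contained in the zero section. Then
\[
\cHom(\cF,\Lambda)\otimes\cG\to\cHom(\cF,\cG)
\]
is an isomorphism near $X_0$, and $\Ss(\cHom(\cF,\cG))\subset\Ss(\cF)+\Ss(\cG)$.
\end{theorem}

\subsection{}
If $X$ is smooth over $k$, then $\xi=p$, and $T$ is the tube of radius $|t|$ around the diagonal of $X\times_kX$. By \ref{comparison}, our $\mh$ is then the tame part of the complex of \cite{SXY}. Above the locus $|t|=|x|^r$, where $x$ is a local coordinate on a curve, $T$ is the tube whose model is the dilatation of order $r$ of \cite{AS,Te}. So \eqref{def} treats all orders $r$ at once.

\subsection{}
Over a field, \cite{SXY} also recovers the class of the characteristic cycle from $\mh$. We do not address the analogous question in mixed characteristic.

\section{Some lemmas on nearby cycles}

\subsection{The algebraic case. Generalities}
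The following d\'evissage is standard.

\begin{lemma}\label{devissage}
Let $Z$ be a closed subset of an affine scheme $P$. As a thick subcategory, $D^b_c(P)$ is generated by the objects $f_*\Lambda$, where $f:Y\to P$ is projective, $Y$ is regular and connected, and $f^{-1}(Z)$ is either $Y$ or the support of a strict normal crossings divisor.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the thick subcategory they generate. We show that $g_*\Lambda\in\mathcal C$ for every projective $g:P'\to P$, by induction on $\dim P'$. It suffices to treat $g_*\Lambda_U$ for one dense open $U\subset P'$, and we may assume $P'$ integral. By \cite[Exp.~X, 2.1 and 2.4]{ILO}, there is a projective alteration $b:Y\to P'$ of degree prime to $\ell$ such that $gb$ is as in the statement. Choose $U$ over which $b$ is finite and flat. Then $\Lambda_U$ is a summand of $b_*\Lambda_{b^{-1}U}$, and $g_*b_*\Lambda_{b^{-1}U}\in\mathcal C$ by induction.

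It follows that $g_!\Lambda\in\mathcal C$ for $g$ quasi-projective. Finally, a local system on a connected stratum is a summand of the direct image of its pull-back to an \'etale cover of degree prime to $\ell$. We can choose this cover so that the monodromy becomes an $\ell$-group. The pull-back is then an iterated extension of constant sheaves.
\end{proof}

Let $Y\subset P$ be a closed immersion of regular schemes with ideal $I$. Let $\tilde P=\Spec\mathcal O_P[s,I/s]$ be the deformation to the normal bundle $N=\{s=0\}$, and let $j:P\times\Gm\to\tilde P$ be the open immersion. For $\cG\in D^b_c(P)$, put
\[
\nu^m_Y\cG=j_*(\cG\boxtimes\cK_m)|_{N_0},\qquad\nu_Y\cG=\varinjlim_m\nu^m_Y\cG,\qquad\mu_Y\cG=\Four\nu_Y\cG.
\]
We call $\nu_Y\cG$ the \emph{tame Verdier specialization} \cite{Ve}.

\begin{lemma}\label{finite}
The complex $\nu_Y\cG$ is bounded and constructible.
\end{lemma}
\begin{proof}
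We prove this for $\varinjlim j_*(j^*K\otimes s^*\cK_m)|_{s=p=0}$, where $K$ is constructible on any scheme with a function $s$. This functor commutes with proper direct images. By \ref{devissage}, we may assume that $K=\Lambda$, that the scheme is regular, and that $s=0$ is supported on a strict normal crossings divisor.

By purity and Abhyankar's lemma, the sheaves $R^aj_*s^*\cK_m$ are locally constant along the strata. At a point lying on $r$ branches, the stalk of the colimit is $H^*(\Gamma^r,C^0(\Gamma,\Lambda))$. Here $\Gamma=\prod_{q\ne p}\mathbf Z_q(1)$, and $\Gamma^r$ acts through a map $\Gamma^r\to\Gamma$ with open image. By Shapiro's lemma, this is a finite sum of copies of $H^*(\Gamma^{r-1},\Lambda)$. A filtered colimit of local systems with finite stalks is a local system.
\end{proof}

\subsection{Some compatibilities}
The next two lemmas are proved in the appendix.

\begin{lemma}\label{smooth}
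For $X$ regular, $X^\dd\to\Spd k$ is smooth. On a chart with $n$ coordinates, its dualizing complex is $\Lambda(n)[2n]$. For $\cF,\cG\in D^b_c(X)$, we have on $X^\dd\times X^\dd$
\[\cHom(\cF,\Lambda)\boxtimes\cG\simeq\cHom(\mathrm{pr}_1^*\cF,\mathrm{pr}_2^*\cG).\]
\end{lemma}

\begin{lemma}\label{tube}
Let $P$ be any scheme, $Z\subset P_0$ a closed subset and $K\in D^b_c(P)$. Then $K|_Z\simeq\lambda_*(K|_{]Z[})$.
\end{lemma}

We now show that the fibres of the dilatation behave like balls, although the untilt varies along them.

\begin{proposition}\label{basechange}
Let $\varphi$, lying over $\bar\varphi$, be one of the following morphisms, all schemes being regular:
\begin{enumerate}
\item[(a)] $p_2:T_i\to\cT_Y$ over $\rho$, for a closed immersion $i:Y\to P$;
\item[(b)] $T_i\to T_{qi}$ over $dq$, for any $i:Y\to P$ and a smooth $q:P\to X$;
\item[(c)] $p_{13}:T_f\times_{\cX}T\to T_f$ over the addition of $f^*FTX$, for any $f:Y\to X$.
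\end{enumerate}
Then $\varphi$ is smooth, $\bar\varphi^*\lambda_*\simeq\lambda_*\varphi^*$, and $\varphi_\natural\lambda^*\simeq\lambda^*\bar\varphi_\natural$.
\end{proposition}
\begin{proof}
The morphism $\varphi$ is the restriction to an open subsheaf of a base change of $Y^\dd\to\Spd k$, of $P^\dd\to X^\dd$, or of $X^\dd\to\Spd k$. So it is smooth. The two maps in the statement are adjoint to each other, and the second commutes with base change. We may therefore replace the target of $\varphi$ by a geometric point $\Spa(L,L^+)$, and the target of $\bar\varphi$ by $\Spec\bar L$.

We claim that the source of $\varphi$ then has a root cover $\pi$ by a ball $\bB^d$, lying over a universal homeomorphism from $\bA^d_{\bar L}$ to the source of $\bar\varphi$.

In case (a), let $z$ be the point. Applying \ref{chart}(2) to $Y$ and to $z$ modulo $J_z$ gives $y_0$ with $i(y_0)\sim z$. The fibre is $\{y:y\sim y_0\}$, and the claim follows from \ref{chart}(3) and the cocycle relation. In case (c) the fibre is an equivalence class in $\cX$, and the same argument applies. In case (b) the untilt is fixed. Relative \'etale coordinates for $q$, centred at a point of the fibre and divided by $t^\sharp$, identify the fibre with the closed unit polydisc over $(L^\sharp,L^{\sharp+})$. We take the root cover for these coordinates.

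For $\cH\in D^+(\Spa(L,L^+))$, consider
\[
\bar\varphi^*\lambda_*\cH\to\lambda_*\varphi^*\cH\to\lambda_*\pi_*\pi^*\varphi^*\cH.
\]
The composite is an isomorphism by \eqref{ball}. The second arrow is split injective by \eqref{split}. So both arrows are isomorphisms. Hence $\varphi_\natural\lambda^*\to\lambda^*\bar\varphi_\natural$ is an isomorphism on bounded complexes, and then on all complexes by passage to colimits.
\end{proof}

\begin{proposition}\label{comparison}
For $\cG\in D^b_c(P)$, we have $\lambda_*((\cG\otimes\cK_m)|_{\cT_Y})\simeq\nu^m_Y\cG$, compatibly with $m$.
\end{proposition}
\begin{proof}
Let $\cU$ be the locus $s\ne0$ in $]N_0[\ \subset\tilde P^\dd$. By (D1) and \ref{tube},
\[\nu^m_Y\cG\simeq\lambda_*((\cG\boxtimes\cK_m)|_{\cU}).\]
A point of $\cU$ is a point $z$ of $P^\dd$ with a pseudo-uniformizer $s$ of $R^\sharp$ dividing $z(I)$. Let $\mathcal W\subset\cU\times S$ be the open subsheaf on which $s/t^\sharp-1$ is topologically nilpotent. Forgetting $s$ makes $\mathcal W$ an open disc over $\cT_Y$. Forgetting $t$ gives a smooth map $\mathcal W\to\cU$ whose geometric fibres are perfectoid open discs. By (D2) and (D4), both pull-backs to $\mathcal W$ are fully faithful.

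On $\mathcal W$, the two maps to $P^\dd$ agree, and so do the two reductions to $N_0$. The $m$-th roots of $s$ and of $t$ correspond canonically, since $s/t^\sharp$ has a unique $m$-th root reducing to $1$. So the two direct images to $N_0$ coincide.
\end{proof}

\subsection{Some vanishing criteria}

\begin{proposition}\label{estimate}
If $\cG\in D^b_c(P)$ is micro-supported on $C$, then $\supp\mu_Y\cG\subset C$.
\end{proposition}
\begin{proof}
We may assume that $Y$ is defined by a regular sequence $g_1,\dots,g_c$. Let $(y,\eta)$ be a geometric point of $Y_0\times\bA^c$ with $\sum\eta_i^pw(g_i)\notin C$. We show that $\Four\nu_Y^m\cG$ vanishes at this point. If $\eta=0$, then $\cG$ vanishes near $y$, so we assume $\eta\ne0$.

We first pass to a divisor. Put $P'=P\times(\bA^c\smallsetminus0)$ and $H=\{\eta\cdot g=0\}\subset P'$. Embed $P\times\Gm$ in $P\times\Gm\times\bP^c$ by $[s:g_1:\dots:g_c]$. Take the direct image of $\cG\boxtimes\cK_m$ to $P\times\bA^1\times\bP^c$, and let $K$ be its restriction to $s=p=0$. On the affine part $v_0\neq0$ of $\bP^c$, the complex $K$ is $\nu_Y^m\cG$. The correspondence
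\[
\Bigl\{\sum_{i\ge1}\eta_iv_i=vv_0\Bigr\}\subset\bP^c\times\bigl((\bA^c\smallsetminus0)\times\bA^1_v\bigr)
\]
is smooth over the first factor and proper over the second. So the associated transform commutes with the direct image and the restriction just taken. It carries the above embedding to the graph $v=\eta\cdot g/s$. Hence it carries $K$ to $\nu_H^m(\cG|_{P'})$.

The fibre of the correspondence over $\eta$ is the union of $\bA^c$, on which $v=\sum\eta_iv_i$, and of $\bP^{c-2}\times\bA^1_v$. On the second piece, $K$ is constant in $v$. Taking cohomology with compact support against $\mathcal L_\psi(v)$ therefore gives
\[
(\Four\nu_Y^m\cG)_{(y,\eta)}\simeq R\Gamma_c\bigl(\bA^1_v,\ \nu_H^m(\cG|_{P'})_{(y,\eta)}\otimes\mathcal L_\psi(v)\bigr).
\]
So it suffices to show that $\nu^m_H(\cG|_{P'})$ is constant on the line above $(y,\eta)$.

At this point $w(\eta\cdot g)=\sum\eta_i^pw(g_i)$. After shrinking $P'$, the scheme $H$ is thus regular and $H\to P$ is $C$-transversal. Let
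\[P_m=\{\eta\cdot g=s^mv\}\subset P'\times\bA^2.\]
Its divisor $s=0$ is $H\times\bA^1$, and the complement $j$ of this divisor is smooth over $P$. So $P_m$ is regular, and both $P_m\to P$ and $H\times\bA^1\to P$ are $C$-transversal. By \ref{FW}, the immersion $H\times\bA^1\to P_m$ is $\cG|_{P_m}$-transversal near the fibre at $p$. Equivalently, $\cG\otimes j_*\Lambda\simeq j_*j^*\cG$ there. Hence $\nu^m_H(\cG|_{P'})\simeq\cG|_{H_0}\otimes\Theta$, which is constant on the lines.
\end{proof}

Let $\kappa:T\to X^\dd\times X^\dd$ be the smooth map that forgets $t$. Since the diagonal reduces to the zero section, there is a restriction map $\lambda^*\delta_0\to\Delta_*\Lambda$.

\begin{lemma}\label{annuli}
A nonempty geometric fibre of $\kappa$ has the form $\{|d|\le|t|\}$ with $d\in L^{\circ\circ}$, and $d=0$ exactly on the diagonal. The preimage in it of the complement of the zero section is $\{|t|=|d|\}$. For $\cH\in D(X^\dd\times X^\dd)$, we have
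\[
\kappa_*\cHom(\Delta_*\Lambda,\kappa^*\cH\otimes\cK_m)\simeq\kappa_*\cHom(\lambda^*\delta_0,\kappa^*\cH\otimes\cK_m).
\]
\end{lemma}
\begin{proof}
If the fibre over $(x,x')$ is nonempty, then $\bar x=\bar x'$. In a chart, write $x=x_a$ and choose $b_i\in L^{\circ\circ}$ with $b_i^\sharp=x'(f_i)-\theta'(a_i)$. Then $x'$ comes from the good point with coordinates $a_i+[b_i]$. By \ref{chart}(3), we have $x\sim x'$ if and only if $t$ divides all the $b_i$, and in that case $\partial(f_i)$ is the class of $b_i/t$. Take for $d$ a $b_i$ of largest absolute value.

Let $K$ be the kernel of $\lambda^*\delta_0\to\Delta_*\Lambda$. It vanishes on the fibres with $d=0$. On the other fibres, it is the constant sheaf on the complement of the circle $|t|=|d|$ in the annulus. By (D4), applied with the coordinate $t^{1/m}$, we get $\kappa_\natural(K\otimes\cK_m)=0$. Since $\cK_m$ is self-dual, the last assertion follows by adjunction.
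\end{proof}

We now let $t$ tend to $0$. In order to work with locally spatial diamonds, we multiply everything by a second copy $S'=\Spd k((t'))$ of $S$; this is a smooth base change. Fix a geometric point $x$ of rank one of $X^\dd\times S'$. Let $\cU$ run through the spatial \'etale neighbourhoods of $(x,x)$ in $X^\dd\times X^\dd\times S'$. For $r\ge1$, let $T(\cU,r)\subset\cU\times S$ be the part of the preimage of $T$ where $|t|\le|t'|^r$. Put
\[
\Psi(K)=\varinjlim_{\cU,r}R\Gamma(T(\cU,r),K).
\]

\begin{lemma}\label{limit}\leavevmode
\begin{enumerate}
\item If $K\in D^+(T)$ satisfies $p_{1*}K=0$ or $p_{2*}K=0$, then $\Psi(K)=0$.
\item For $\cH\in D^+(\cU)$, we have
\[\Psi(\cH)\simeq\cH_{(x,x)}\otimes\Theta,\qquad\Psi(\cHom(\lambda^*\delta_0,\cH))\simeq(\Delta^!\cH)_x\otimes\Theta.\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\bar S=\Spd k[[t]]$. The inequalities defining $T$ define a subsheaf $\bar T\subset X^\dd\times X^\dd\times\bar S$. It contains $T$ as the open locus $j:\{t\ne0\}\to\bar T$, and its locus $t=0$ is the diagonal. The projection $p_1:\bar T\to X^\dd\times\bar S$ is separated. It is also quasi-compact, because the map $u\mapsto x_{a(u)}$ of \ref{chart}(3) is defined for every $t\in R^{\circ\circ}$ and is onto the fibre on geometric points.

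Over $t=0$, the map $p_1$ is an isomorphism. By (D3), $(j_*K)|_{t=0}$ is thus identified with $(p_{1*}j_*K)|_{t=0}$, which is zero if $p_{1*}K=0$. The same holds for $p_2$. By (D3) again, $\Psi(K)$ is the stalk of $j_*K$ at $(x,x,0)$.

(2) The image $\cU_r$ of $T(\cU,r)$ in $\cU$ is the open set where the two points are equivalent for $t=t'^r$. The $\cU_r$ are cofinal among the neighbourhoods of $(x,x)$. The geometric fibres of $T(\cU,r)\to\cU_r$ are the sets $\{|d|\le|t|\le|t'|^r\}$. So (D4) gives
\[R\Gamma(T(\cU,r),\cH)\simeq R\Gamma(\cU_r,\cH)\otimes\Theta,\]
whence the first formula. The proof of \ref{annuli} applies to these fibres as well, and allows us to replace $\lambda^*\delta_0$ by $\Delta_*\Lambda$. The second formula is then the first one for $\Delta_*\Delta^!\cH$.
\end{proof}

\section{Proof of the theorems}
Put $V=FTX$. For $\cF\in D^b_c(X)$, put $\Ss_\mu(\cF)=\supp\mu_1(\cF,\cF)$. This set is conical. Indeed, for $a\in k^\times$, the automorphism $t\mapsto at$ preserves $T$ and $\cF$ and multiplies the reduction by $a^{-p}$; and the construction commutes with finite extensions of $k$.

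\subsection{The cut-off functors}
Let $f:Y\to X$ be a morphism of regular schemes. For $B\in D^b_c(f^*V)$ and $\cG\in D(\cY)$, use $T_f$ to define
\[
B*\cG=p_{2!}(\lambda^*B\otimes p_1^*\cG)\in D(\cX).
\]
For $f=\id$, adjunction gives
\begin{equation}\label{adjunction}
R\Hom(B*\cF,\cG)\simeq R\Hom(\Four B,\mu_1(\cF,\cG)).
\end{equation}
Put $B_\Omega=\Four^{-1}\Lambda_\Omega$, where $\Lambda_\Omega$ is the extension by zero, and put $E_\Omega=B_\Omega*-$. The maps $\lambda^*B_\Omega\to\lambda^*\delta_0\to\Delta_*\Lambda$ define $c:E_\Omega\to\id$.

\begin{lemma}\label{idempotent}
Suppose that $\Four B$ vanishes outside $f^*\Omega$. Then $c$ induces an isomorphism $E_\Omega(B*\cG)\simeq B*\cG$. If $f=\id$, it also induces $B*E_\Omega\cG\simeq B*\cG$.
\end{lemma}
\begin{proof}
For kernels $K$ on $T_f$ and $K'$ on $T$, put $K\circ K'=p_{13!}(p_{12}^*K\otimes p_{23}^*K')$. For the first assertion, it suffices to show that both arrows in
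\[
\lambda^*B\circ\lambda^*B_\Omega\to\lambda^*B\circ\lambda^*\delta_0\to\lambda^*B\circ\Delta_*\Lambda=\lambda^*B
\]
are isomorphisms. This is local, so let $X$ be a chart. The dualizing complexes of $p_{13}$ and of the addition are then both $\Lambda(n)[2n]$. So \ref{basechange}(c) gives an isomorphism
\begin{equation}\label{symbol}
\lambda^*B\circ\lambda^*B'\simeq\lambda^*(B\star f^*B'),
\end{equation}
natural in $B$ and $B'$. The first arrow is thus induced by $\Four B\otimes\Lambda_{f^*\Omega}\to\Four B$, which is an isomorphism.

On the support of $\mathrm{pr}_2^*\delta_0$, addition coincides with $\mathrm{pr}_1$. By the projection formula and base change, the second arrow is therefore obtained by tensoring $\lambda^*B$ with a pull-back of the restriction map $p_{2!}\lambda^*\delta_0\to\Lambda$. The source of this map is isomorphic to $\Lambda$, by \ref{basechange}(a) with $Y=P$. So it suffices to see that the map is injective on stalks.

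By \ref{chart}(3) and \eqref{split}, on a stalk it is a split injection into $R\Gamma_c(\bB^n,\lambda^*\delta_0)$, followed by restriction to the centre of the ball. The set $\lambda^{-1}(0)\subset\bB^n$ is closed in projective space. So this group is $R\Gamma(\bB^n,\lambda^*\delta_0)$, which by \eqref{ball} consists of the constants. This proves the first assertion. The second follows by exchanging the two factors of $T$, which acts by $-1$ on $V$.
\end{proof}

Taking $B=B_\Omega$ shows that $E_\Omega c$ and $cE_\Omega$ are isomorphisms. For $\Omega''=\Omega\cap\Omega'$, the map $E_{\Omega''}E_{\Omega''}\to E_\Omega E_{\Omega'}$ is an isomorphism by \eqref{symbol}. This proves \ref{cutoff}(1).

In particular $E_\Omega$ is a colocalization. So there are no nonzero maps from its image to its kernel, and
\begin{equation}\label{quotient}
\Hom_{D(\cX;\Omega)}(\cF,\cG)=\Hom(E_\Omega\cF,\cG)=H^0(\Omega,\mu_1(\cF,\cG)).
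\end{equation}
Replacing $\cG$ by $\cG\otimes\cK_m$ and passing to the colimit proves \ref{cutoff}(3).

\begin{proposition}\label{support}
Let $\cF,\cG\in D^b_c(X)$.
\begin{enumerate}
\item We have $E_\Omega\cF=0$ if and only if $\Omega\cap\Ss_\mu(\cF)=\emptyset$.
\item If $\Four B$ vanishes on $f^*\Ss_\mu(\cF)$, then $R\Hom(B*\cG',\cF)=0$ for all $\cG'\in D(\cY)$. If moreover $f=\id$, then $B*\cF=0$.
\item We have $\supp\mh(\cF,\cG)\subset\Ss_\mu(\cF)\cap\Ss_\mu(\cG)$, with equality for $\cF=\cG$.
\item For $q:P\to X$ smooth, $\Ss_\mu(q^*\cF)\subset q^\circ\Ss_\mu(\cF)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) If $\Omega$ misses $\Ss_\mu(\cF)$, then $c:E_\Omega\cF\to\cF$ is zero by \eqref{quotient}. Since $E_\Omega c$ is an isomorphism, $E_\Omega\cF=0$. Conversely, let $E_\Omega\cF=0$. By \ref{idempotent}, $B*\cF=0$ whenever $\Four B$ vanishes outside $\Omega$. So $\mu_1(\cF,\cF)|_\Omega=0$ by \eqref{adjunction}.

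(2) Apply (1) and \ref{idempotent} to the complement $\Omega$ of $\Ss_\mu(\cF)$.

(3) The functors $B*-$ commute with $\otimes\,\cK_m$, and $\cK_m$ is self-dual. So the inclusion follows from (2) and \eqref{adjunction}. Suppose that $\mh(\cF,\cF)$ vanishes on $\Omega$. Then the composite $E_\Omega\cF\to\cF\to\cF\otimes\cK_m$ is zero for some $m$. Applying $E_\Omega$, we find that $E_\Omega\cF\to E_\Omega\cF\otimes\cK_m$ is zero. This map is injective on cohomology sheaves, so $E_\Omega\cF=0$.

(4) Let $B\in D^b_c(FTP)$ be such that $\Four B$ vanishes on $q^\circ\Ss_\mu(\cF)$. Apply \ref{basechange}(b) with $i=\id_P$. The two maps $p_2$, on $T_i$ and on $T_q$, have the dualizing complex of $P^\dd$. Adjunction therefore gives
\[
R\Hom(B*q^*\cF,q^*\cF)\simeq R\Hom((dq_\natural B)*q^*\cF,\cF).
\]
Up to shift and twist, $\Four dq_\natural B$ is $dq^{\vee*}\Four B$, which vanishes on $q^*\Ss_\mu(\cF)$. So the right side is zero by (2). We conclude by \eqref{adjunction}.
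\end{proof}

\subsection{Reduction to Verdier's specialization}\label{upper}
We prove that $\mh(\cF,\cG)$ is bounded and constructible, and that it is supported in $C$ whenever $\cG$ is micro-supported on $C$. We may assume $X$ affine. For fixed $\cG$, the complexes $\cF$ with these properties form a thick subcategory. By \ref{devissage} we may take $\cF=f_*\Lambda$, where $Y$ is regular and $f:Y\to X$ is a closed immersion $i:Y\to P=\bP^r_X$ followed by the projection $q$.

By proper base change and duality, $\mh(f_*\Lambda,\cG)$ is the direct image of $\Four K$ by the proper map $f^*V^\vee\to V^\vee$. Here
\[
K=\varinjlim_m\lambda_*p_2^!(\cG\otimes\cK_m)\in D(f^*V)
\]
is computed on $T_f$. Over a chart of $Y$ with $d$ coordinates, $p_2^!=p_2^*(d)[2d]$. Applying \ref{basechange}(b), then \ref{basechange}(a), then \ref{comparison}, we get
\[dq^*K\simeq\rho^*\nu_Y(q^*\cG)(d)[2d]=\rho^!\nu_Y(q^*\cG).\]
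After Fourier transform, this reads
\begin{equation}\label{generator}
dq^\vee_*\,\Four K\,(-r)[-2r]\simeq\rho^\vee_*\,\mu_Y(q^*\cG)\qquad\text{on }i^*FT^*P.
\end{equation}
The maps $dq^\vee$ and $\rho^\vee$ are closed immersions. So $\Four K$ is bounded and constructible by \ref{finite}. If $\cG$ is micro-supported on $C$, the right side is supported in $q^\circ C$ by \ref{estimate}. Hence $\Four K$ is supported in $f^*C$, as required.

The case $r=0$ of \eqref{generator} is \ref{main}(3). With \ref{support}(3), we also obtain
\begin{equation}\label{minimal}
\Ss_\mu(\cG)\subset C\quad\text{if $\cG$ is micro-supported on $C$,}
\end{equation}
and, for a closed immersion $i$ of regular schemes,
\begin{equation}\label{conormal}
\Ss_\mu(i_*\Lambda)\subset FN^\vee.
\end{equation}

To finish the proof of \ref{main}(1), note that $e_*\Four$ is the $!$-restriction to the zero section. Thus
\[
e_*\mu_1(\cF,\cG\otimes\cK_m)\simeq\lambda_*p_{1*}\cHom\bigl(\lambda^*\delta_0,\cHom(p_1^*\cF,p_2^!\cG)\otimes\cK_m\bigr).
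\]
The functor $\lambda_*p_{1*}$ factors through $\kappa_*$. By \ref{annuli} we may therefore replace $\lambda^*\delta_0$ by $\Delta_*\Lambda$, which gives $\lambda_*(\cHom(\cF,\cG)\otimes\cK_m)$. By \ref{comparison} with $Y=P=X$, this is $\cHom(\cF,\cG)|_{X_0}\otimes\Theta$. The summand $\Lambda(-1)[-1]$ of $\Theta$ dies in the colimit over $m$.

\subsection{The case of two transversal sheaves}

\begin{proposition}\label{transversal}
If $\Ss_\mu(\cF)\cap\Ss_\mu(\cG)$ lies in the zero section, then $\cHom(\cF,\Lambda)\otimes\cG\to\cHom(\cF,\cG)$ is an isomorphism near $X_0$. If $\Ss_\mu(\cG)$ is empty, then $\cG$ vanishes near $X_0$.
\end{proposition}
\begin{proof}
Every point of $X$ whose closure meets $X_0$ is the image of a geometric point of rank one of $X^\dd$. To see this, dominate a local ring of the closure by a valuation ring of rank one. By constructibility, it suffices to check both assertions at such a point. We lift it to a point $x$ of $X^\dd\times S'$, and we may assume that $X$ is a chart.

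Put $\cH=\cHom(\mathrm{pr}_1^*\cF,\mathrm{pr}_2^*\cG)$ on $X^\dd\times X^\dd$. Then $\Delta^!\cH=\cHom(\cF,\cG)\otimes\Delta^!\Lambda$, and $\Delta^*\cH=\cHom(\cF,\Lambda)\otimes\cG$ by \ref{smooth}. Our map, tensored with the invertible complex $\Delta^!\Lambda$, is thus the canonical map
\[
\gamma_{\cH}:\Delta^*\cH\otimes\Delta^!\Lambda\to\Delta^!\cH.
\]

For $B\in D^b_c(V)$, put $K_B=\cHom(\lambda^*B,\kappa^*\cH)$ and $\Psi(B,\cH)=\Psi(K_B)$. Up to shift and twist, we have for all $\cG'\in D(\cX)$
\[
p_{2*}K_B=\cHom(B*\cF,\cG),\qquad R\Hom(\cG',p_{1*}K_B)=R\Hom(B*(\cG'\otimes\cF),\cG).
\]
By \ref{support}(2), $p_{2*}K_B=0$ if $\Four B$ vanishes on $\Ss_\mu(\cF)$, and $p_{1*}K_B=0$ if $\Four B$ vanishes on $\Ss_\mu(\cG)$. In both cases $\Psi(B,\cH)=0$, by \ref{limit}(1).

If $\Ss_\mu(\cG)$ is empty, take $\cF=\Lambda$ and $B=\Lambda_V$. Then \ref{limit}(2) gives $\cG_x=0$, which is the second assertion.

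For the first assertion, let $\Omega$ be the complement of the zero section. By hypothesis, $\Lambda_\Omega$ is an extension of a sheaf vanishing on $\Ss_\mu(\cG)$ by a sheaf vanishing on $\Ss_\mu(\cF)$. So $\Psi(B_\Omega,\cH)=0$. By \eqref{conormal}, this applies in particular to $\cF=\cG=\Lambda$, and gives $\Psi(B_\Omega,\Lambda)=0$.

The stalk $M=\cH_{(x,x)}$ is a finite sum of shifts of $\Lambda$. On some \'etale neighbourhood $\cU$, there is therefore a map $M_\cU\to\cH$ inducing the identity on this stalk. Its cone $\cH'$ satisfies $\Psi(B_\Omega,\cH')=0$. It also satisfies $\Psi(\Lambda_V,\cH')=0$, by \ref{limit}(2). The distinguished triangle
\[
B_\Omega\to\delta_0\to\Lambda_V(n)[2n]
\]
gives $\Psi(\delta_0,\cH')=0$. By \ref{limit}(2), this means $(\Delta^!\cH')_x=0$. So the source and the target of $\gamma_{\cH'}$ vanish at $x$. Since $\gamma_{M_\cU}$ is an isomorphism, $\gamma_\cH$ is an isomorphism at $x$.
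\end{proof}

\subsection{End of the proofs}
We show that $\cF$ is micro-supported on $\Ss_\mu(\cF)$. The condition on $\supp\cF$ is the second assertion of \ref{transversal}, applied outside the projection of $\Ss_\mu(\cF)$.

Let $h:Y\to X$ be $\Ss_\mu(\cF)$-transversal. Locally, write $h=qi$ with $i:Y\to P$ a closed immersion and $q$ smooth. Transversality means that $FN^\vee$ meets $q^\circ\Ss_\mu(\cF)$ only in the zero section. By \eqref{conormal} and \ref{support}(4), Proposition \ref{transversal} applies to the pair $(i_*\Lambda,q^*\cF)$. It says that $i^!\Lambda\otimes h^*\cF\to i^!q^*\cF$ is an isomorphism near $Y_0$. So $h$ is $\cF$-transversal there.

Together with \eqref{minimal}, this shows that $\Ss(\cF)$ exists and equals $\Ss_\mu(\cF)$. Now \ref{main}(2) and \ref{cutoff}(2) follow from \ref{support}, and the first assertion of \ref{pairs} follows from \ref{transversal}.

It remains to prove the estimate in \ref{pairs}. The sum $C=\Ss(\cF)+\Ss(\cG)$ is closed, because addition is finite on $\Ss(\cF)\times_{X_0}\Ss(\cG)$. The complex $\cHom(\cF,\cG)$ vanishes near every point of $X_0$ outside the projection of $C$.

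Let $h=qi$ be $C$-transversal, and work near a point of $Y_0$ lying over this projection. There $h$ is transversal to $\Ss(\cF)$ and to $\Ss(\cG)$, and the sets $h^\circ\Ss(\cF)$ and $h^\circ\Ss(\cG)$ meet only in the zero section. Apply the first assertion of \ref{pairs} to the pairs $(\cF,\cG)$, $(q^*\cF,i_*\Lambda)$ and $(h^*\cF,h^*\cG)$ in turn. We get
\[
h^*\cHom(\cF,\cG)\simeq h^*\cHom(\cF,\Lambda)\otimes h^*\cG\simeq\cHom(h^*\cF,\Lambda)\otimes h^*\cG\simeq\cHom(h^*\cF,h^*\cG).
\]
After tensoring with $h^!\Lambda$, the last term becomes $\cHom(h^*\cF,h^!\cG)=h^!\cHom(\cF,\cG)$. So $h$ is $\cHom(\cF,\cG)$-transversal, and the three theorems are proved.

\appendix
\section{Proof of Lemmas \ref{smooth} and \ref{tube}}

\subsection{Proof of \ref{smooth}}
We may assume that $X$ is a chart. The map $a:X^\dd\to\Spd k$ is compactifiable, representable in locally spatial diamonds and of finite transcendence dimension, since this holds for $Q^\dd\to\Spd W$ and for $\Spd W\to\Spd k$. By \ref{chart}(4), $X^\dd$ has a root cover $\pi$ whose source is smooth over $\Spd k$. So $\pi_*\Lambda$ is universally locally acyclic \cite[IV.2.11]{FS}, and so is its summand $\Lambda$. By \cite[IV.2.33]{FS}, smoothness follows once we show that $a^!\Lambda\simeq\Lambda(n)[2n]$.

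First let $X=\Spec W$. The ring of integers of the completed cyclotomic $\mathbf Z_p$-extension of $W[1/p]$ has tilt $k[[u^{1/p^\infty}]]$. This gives a proper map $\pi':\Spd k[[u]]\to\Spd W$, whose source is the open unit disc over $\Spd k$. Let $\tau$ be a topological generator of the Galois group. Normalized traces give $\pi'_*\Lambda=\Lambda\oplus\mathcal N$, and $\tau-1$ is invertible on $\mathcal N$ because $\ell\ne p$. Duality gives
\[
a^!\Lambda\oplus\cHom(\mathcal N,a^!\Lambda)\simeq\pi'_*(a\pi')^!\Lambda\simeq\pi'_*\Lambda(1)[2].
\]
The last isomorphism is $\tau$-equivariant. Indeed, $\tau(u)$ is again a uniformizer, so $\tau$ preserves the fundamental class of the disc. Taking the summand on which $\tau=1$ gives $a^!\Lambda\simeq\Lambda(1)[2]$.

In general, $Q^\dd\to\Spd W$ is smooth with dualizing complex $\Lambda(n)[2n]$. For $i:X\to Q$, we have $i^!\Lambda=\Lambda(-1)[-2]$ by Gabber's purity theorem and (D1). Hence $a^!\Lambda\simeq\Lambda(n)[2n]$.

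By \ref{devissage} and \cite[IV.2.11]{FS}, every $\cF\in D^b_c(X)$ is now universally locally acyclic over $\Spd k$. The last assertion is \cite[IV.2.15 and IV.2.19]{FS}, applied to $\mathrm{pr}_2$ and $\mathrm{pr}_1^*\cF$.

\subsection{Proof of \ref{tube}}
For $U\to P$ \'etale, Hensel's lemma maps the part of $]Z[$ above $U\times_PZ$ to $U^\dd$. This defines a map $K|_Z\to\lambda_*(K|_{]Z[})$, which is compatible with proper direct images by (D1). By \ref{devissage}, we may assume that $K=\Lambda$, that $P$ is regular, and that $Z$ is either $P$ or a strict normal crossings divisor.

The tubes of the components of $Z$ form an open cover of $]Z[$, and their intersections are the tubes of the intersections. By Mayer--Vietoris, we may assume that $Z$ is smooth over $k$. We may also assume that $P$ is a chart.

By \ref{chart}(4), $]Z[$ has a root cover $\pi$ whose source is the tube of $Z$ in $Q_0^\dd$. Locally on $Z$, this tube is the product of $Z^\dd$ and an open polydisc. Moreover $\lambda_*\Lambda=\Lambda$ for the reduction of $Z^\dd$ to $Z$. Indeed, \'etale coordinates reduce this to $Z=\bA^d_k$. The argument of \ref{basechange}, applied to $\bB^d\to\Spd k$, reduces it further to $Z=\Spec k$, which is \cite[27.2]{Sc}.

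Thus the composite $\Lambda\to\lambda_*\Lambda\to\lambda_*\pi_*\Lambda$ is an isomorphism. Its second arrow is split injective by \eqref{split}, so its first arrow is an isomorphism.

\end{document}
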